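\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{collapse_theorem}{Collapse Theorem}
\newtheorem*{window_theorem}{Window Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\D{\mathcal D}

\begin{document}

\title{Spines and the collapse of random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd $n\ge 3$ we find the exact threshold at which a random group with $k\to\infty$ generators and relators of length $n$ becomes trivial. For triangular groups it is $p=(0.01553\ldots)k^{-3/2}$. At any smaller positive constant the group is infinite with probability tending to $1$, but it contains $\Z^2$ with probability bounded away from zero. For fixed $k$ and long relators we locate the collapse up to a polynomial factor.
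\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Calegari--Walker \cite{CW} and Calegari \cite{Calegari} find subgroups of a random group by gluing copies of a relator to one another along a graph, called a {\em spine}. Their groups have density less than a half. We use spines to decide what happens {\em at} density a half, where Gromov \cite{Gromov} discovered that a random group passes from being infinite and hyperbolic to having order at most $2$. Describing this transition is one of the open problems in Ollivier's survey \cite[\S~IV.a]{Ollivier}.

\medskip

The transition has been studied most closely for triangular groups, where each cyclically reduced word of length $3$ in $k$ generators is a relator with probability $p$. The group is infinite and hyperbolic for $p\le k^{-3/2-\epsilon}$; see \cite{Zuk, Ollivier}. Antoniuk--\L uczak--\'Swi\k{a}tkowski \cite{ALS} showed that it is trivial for $p\ge Ck^{-3/2}$. Antoniuk--Friedgut--\L uczak \cite{AFL} showed that the threshold is sharp, without locating it more precisely than $k^{-3/2-o(1)}$. It has been conjectured (see \cite{ALS,AFL}) that the threshold is $ck^{-3/2}$ for a constant $c>0$, and that the group is hyperbolic below it.

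Our main result proves the first half of this conjecture, computes $c$, and disproves the second half. It applies to relators of any fixed odd length. A second result treats a fixed number of generators and long relators. These are the Collapse Theorem and the Window Theorem of \S~\ref{section:statement}. After some preparation in \S~\ref{section:spine}, we prove collapse in \S~\ref{section:construction} and survival in \S~\ref{section:apart}.

\medskip

Here, as in \cite{Calegari}, edges of a spine with the same label can be unglued and reglued at will. This preserves most of the local structure, and the small irregular remainder can be dealt with separately. Calegari's {\em covering move} uses this freedom to turn several copies of a piece into a cover of it. Our layering move resembles its inverse. A van Kampen diagram may use one relator many times, which defeats a direct count. We take it apart into {\em layers} in which no relator is repeated, and show that a typical layer is almost a closed surface and almost planar. Such layers can be counted with the correct exponential rate.

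Other ingredients have earlier sources. Ordering relators by multiplicity is Ollivier's device \cite{Ollivier}, and level sets of multiplicities appear in Babson--Hoffman--Kahle \cite{BHK}. Luria--Peled \cite{LP} used the enumeration of planar triangulations and a second moment argument to prove simple connectivity of random $2$-complexes; \S~\ref{subsection:many} is modeled on their approach.

\section{Statements of the main theorems}\label{section:statement}

A {\em letter} is a generator or its inverse. An event holds {\em with overwhelming probability} if its probability tends to $1$.

We begin with many generators. Fix an odd $n\ge 3$ and a real $x>0$, and let $k\to\infty$. Let $R$ contain each cyclically reduced word of length $n$ in $k$ generators independently with probability
$$p=\frac{x}{2n\,(2k)^{n/2}},$$
and let $G$ be the group with relators $R$.

Let $a_s$ be the number of rooted planar maps with $s$ faces, all of degree $n$, and no vertex of degree $1$. Loops and multiple edges are allowed. We shall see that $a_s^{1/s}$ has a limit $\mu=\mu_n$ as $s\to\infty$ through even values.

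\begin{collapse_theorem}
Let $n\ge 3$ be odd.
\begin{enumerate}
\item If $x>1/\mu_n$, then $G$ is trivial with overwhelming probability.
\item If $x<1/\mu_n$, then $G$ surjects onto a non-elementary hyperbolic group with overwhelming probability.
\item If $x<1/\mu_n$, then the probability that $G$ is hyperbolic and the probability that $G$ contains $\Z^2$ both stay bounded away from zero.
\end{enumerate}
\end{collapse_theorem}

\begin{example}
For triangles, $\mu_3=3.7927\ldots$ is the largest root of
$$(\mu^2+4)^3=432\mu^2;$$
see \S~\ref{subsection:constant}. So the triangular group collapses at $p=ck^{-3/2}$, where
$$c=\frac{1}{12\sqrt2\,\mu_3}=0.01553\ldots$$
\end{example}

We turn to few generators. Fix $k\ge 2$, put $q=2k-1$, and let $n\to\infty$. Now $G$ has $N$ relators, chosen independently and uniformly from the cyclically reduced words of length $n$.

\begin{window_theorem}
For each $k\ge 2$ there is a constant $C$ such that the following hold with overwhelming probability.
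\begin{enumerate}
\item If $N\ge Cq^{n/2}n^{-3}$, then $G$ has order at most $2$.
\item If $k<N\le q^{n/2}n^{-20}$, then $G$ is infinite, torsion-free and hyperbolic.
\end{enumerate}
\end{window_theorem}

\begin{example}
Write $N=q^{n(1/2-f)}$. The best earlier bounds that we know are in \cite{DJKLMS}:
\begin{itemize}
\item collapse for $f\le (1/4-o(1))\log_q n/n$, following an argument of Kozma; and
\item hyperbolicity for $f$ at least a large constant times $(\log n/n)^{1/3}$.
\end{itemize}
The Window Theorem improves both, and shows that the transition occurs when $f$ is of order $\log n/n$.
\end{example}

Two things are left open. We do not treat even $n$ in the Collapse Theorem, and we do not close the gap between the exponents $3$ and $20$ in the Window Theorem.

\section{Spines}\label{section:spine}

\subsection{Definitions}

We use spines with two sheets along each edge. We drop the regularity conditions of \cite{Calegari}, and we allow some edges to remain unglued.

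\begin{definition}
A {\em spine} $\Sigma$ is a finite collection of $n$-gons, called {\em faces}, together with a pairing of some of their sides. Two paired sides are identified in one of the two possible ways. Paired sides are {\em glued}, and the others are {\em free}.
\end{definition}

The quotient is a compact surface, which we also call $\Sigma$. Let $b(\Sigma)$ be the number of free sides and $c(\Sigma)$ the number of components. Let $g(\Sigma)$ be the sum of $2-\chi$ over the closed surfaces obtained by capping off the components, and put $\omega=b+c+g$. A spine is {\em planar} if $g=0$, and {\em admissible} if no interior vertex has degree $1$. Ungluing edges preserves admissibility and does not increase $g$.

\begin{definition}
A {\em slot} is a relator together with one of its $n$ positions. A spine is {\em labeled} if a relator is written around each face so that glued sides carry the same oriented generator. It is {\em reduced} if two copies of the same slot are never glued to each other.
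\end{definition}

A spine labeled by cyclically reduced words is admissible. The faces of a van Kampen diagram of least area, glued along the edges they share, form a reduced planar spine whose free sides lie on the boundary of the diagram. If there is no nonempty reduced planar spine without free sides, then the presentation complex is diagrammatically reducible, and hence aspherical \cite{Gersten}.

\subsection{Cutting}

\begin{lemma}\label{lemma:cut}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item A planar spine with $s$ faces can be cut into components with at most $J$ faces by ungluing at most $Cns/\sqrt J$ edges.
\item Any spine with $s$ faces can be made planar by ungluing at most $Cn\sqrt{gs}\,\log 2s$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
We remove a vertex from the dual graph by ungluing all the sides of the corresponding face. Then (1) is the theorem of Lipton--Tarjan \cite{LT} that removing $O(s/\sqrt J)$ vertices from a planar graph with $s$ vertices leaves components of size at most $J$.

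A graph with $s$ vertices on a surface with $g\ge 1$ has a set of $O(\sqrt{gs})$ vertices whose removal leaves components of size at most $2s/3$ \cite{GHT}. (For a non-orientable surface, apply this three times in the orientation cover.) Apply it to every non-planar component, and repeat. Each round removes $O(\sum_i\sqrt{g_is_i})=O(\sqrt{gs})$ vertices, and there are $O(\log 2s)$ rounds.
\end{proof}

\subsection{Counting}\label{subsection:counting}

In this subsection $n$ is odd, and constants depend on $n$.

Let $d_s$ be the number of admissible discs with $s$ faces and two free sides, one of which is marked and oriented. Here $s$ is necessarily even. We have $d_2\ge 1$, and $d_s$ grows at most exponentially, as planar maps do.

Gluing the unmarked side of one such disc to the marked side of another shows that $d_{s+t}\ge d_sd_t$. Indeed, the edges joining the two boundary vertices are linearly ordered, so the seam is determined by $s$. By Fekete's lemma $\mu:=\lim d_s^{1/s}$ exists, and $d_s\le\mu^s$.

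We need some standard pieces. Glue two faces along $(n+1)/2$ consecutive sides, and wrap $n-1$ consecutive sides of a third face around the result. This is an admissible disc with one free side, which we call a {\em cap}. It has an interior edge that is not a loop. By capping off the surplus sides of a chain of faces we get, for each $\ell\ge 1$, an admissible disc with $\ell$ free sides and $O(\ell)$ faces which contains a cap.

\begin{lemma}\label{lemma:count}
Count admissible spines with $s$ faces up to isomorphism.
\begin{enumerate}
\item At most $\mu^s(2s)^{Cb}$ of them are planar, have $b$ free sides, and have a free side in every component.
\item At most $\mu^s\exp\bigl(C\sqrt{ws}\,\log^2 2s\bigr)$ of them have $\omega\le w$, where $1\le w\le s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that the spine in (1) is connected. Fill its boundary circles with standard discs, and unglue one non-loop edge inside a cap. The result is an admissible disc with two free sides and $s+O(b)$ faces. The original spine is recovered by naming the $O(b)$ added faces. This proves (1) for connected spines. In general there are at most $b$ components, and we multiply the bounds and sum over their sizes.

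For (2), apply Lemma~\ref{lemma:cut}(2), and also unglue an edge in each closed component. We get a spine as in (1) with $b'=O(\sqrt{ws}\,\log 2s)$ free sides, and there are $(2s)^{O(b')}$ ways to reglue it.
\end{proof}

Part (2) gives $a_s\le\mu^{s+o(s)}$. Closing up a disc with a two-face disc gives $a_{s+2}\ge d_s/s^{O(1)}$. So $\mu$ is the number $\mu_n$ of \S~\ref{section:statement}.

\subsection{The constant for triangles}\label{subsection:constant}

By duality, $\mu_3$ is the growth rate of loopless cubic planar maps, counted by vertices. The number of all rooted cubic planar maps with $2j$ vertices is $2^{2j+1}(3j)!!/((j+2)!\,j!!)$; see \cite{Krikun}. So their generating function in a variable $z$ has its radius of convergence at $z^2=1/(12\sqrt3)$.

Call a graph a {\em cactus} if its cycles are pairwise disjoint. A cubic map which is not a cactus arises from a unique loopless cubic map, its {\em core}, by subdividing edges and hanging cacti from the new vertices by bridges.

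Let $\tau(z)$ count cacti hanging from a bridge, and put $u=1-2z\tau$. An edge with cacti hung along it has weight $1/u$. The first vertex of a hanging cactus either carries two more cacti or lies on a cycle, so $\tau=z\tau^2+z/u$. Equivalently,
$$z^2=u(1-u^2)/4.$$
Thus $\tau$, $1/u$, and the series counting cacti all converge for $z^2<1/(6\sqrt3)$, where $u>1/\sqrt3$.

Each vertex of the core receives weight $y=zu^{-3/2}$, and eliminating $u$ gives $z^2=y^2(1+4y^2)^{-3/2}$ with $y^2<1/2$. All coefficients are nonnegative, and rooting changes them only by polynomial factors. Therefore $y=1/\mu_3$ when $z^2=1/(12\sqrt3)$. This says that $(\mu_3^2+4)^3=432\mu_3^2$ and $\mu_3^2>2$, as claimed.

\section{Constructing spines}\label{section:construction}

A labeled disc with very few free sides is a very short relation. In this section we show that there are enough such discs to collapse the group.

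\subsection{Many generators}\label{subsection:many}

We prove part (1) of the Collapse Theorem. Put $\rho=x\mu>1$, and choose an odd $s=O(\log k)$ with $\rho^s=k^{0.4+o(1)}$. Let $\D$ be the set of admissible discs with $s$ faces and a single, oriented, free side. Then $|\D|=\mu^{s+o(s)}$. The upper bound is Lemma~\ref{lemma:count}. For the lower bound, open a non-loop interior edge of a cap and insert a disc counted by $d_{s-3}$.

A {\em candidate} is a disc in $\D$ with a letter on each edge, using distinct generators on distinct edges, together with a starting corner and a direction in each face. Its faces spell cyclically reduced words. These words are distinct, since two faces with the same word would form a closed surface.

The candidate is {\em present} if all $s$ words lie in $R$. In that case its {\em root}, the generator on the free side, is trivial in $G$. The number $Y$ of present candidates satisfies
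$$\E Y=(1-o(1))\,|\D|\,(2np)^s(2k)^{(ns+1)/2}=k^{1/2+o(1)}\rho^s=k^{0.9+o(1)}.$$

Condition on the presence of one candidate, and consider a second which shares exactly $h\ge 1$ words with it. The shared faces form the same spine $H$ in both discs, because two sides are glued exactly when they carry the same generator. Say $H$ has $b$ free sides. Then $b\ge 1$, and we count as follows.
\begin{itemize}
\item As a part of the first disc, $H$ is determined by its free sides, so there are at most $(ns)^b$ choices for it.
\item The rest of the second disc has $s-h$ faces and at most $b+1$ free sides. By Lemma~\ref{lemma:count}(1) there are at most $\mu^{s-h}(2s)^{O(b)}$ ways to choose it and attach it.
\item The second disc has $(n(s-h)+1-b)/2$ edges not in $H$.
\end{itemize}
So the conditional expected number of present second candidates with given $h$ and $b$ is at most
\begin{equation}\label{eq:overlap}
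\rho^{s-h}\,(2k)^{(1-b)/2}\,(2s)^{O(b)}.
\end{equation}
The sum of these bounds is $k^{0.4+o(1)}=o(\E Y)$. Candidates with no common word are independent. By Chebyshev's inequality, $Y\ge \E Y/2$ with overwhelming probability.

Now count only second candidates with the same root as the first. Those sharing no word contribute at most $\E Y/k=o(1)$, by symmetry. If the root does not occur in $H$, then the generator on one new edge is prescribed, and \eqref{eq:overlap} improves by a factor $1/k$. If the root occurs in $H$ and $h<s$, then $H$ has a second free side, so $b\ge 2$. These two cases contribute $k^{-0.1+o(1)}$. The case $h=s$ contributes $k^{o(1)}$.

Hence with overwhelming probability there are at most $k^{0.95}$ ordered pairs of present candidates with a common root. By the Cauchy--Schwarz inequality, at least $Y^2/k^{0.95}\ge k^{0.8}$ generators are trivial.

To finish, expose $R$ in two independent rounds, with parameters $x_1>1/\mu$ and $x_2=x-x_1>0$. The first round kills a set $A$ of at least $k^{0.8}$ generators. For a generator $y\notin A$, the second round contains no word $ya_1\cdots a_{n-1}$ with all $a_i\in A$ with probability at most
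$$\exp\bigl(-\Omega(k^{0.8(n-1)-n/2})\bigr)\le\exp\bigl(-\Omega(k^{0.1})\bigr).$$
So every generator is trivial with overwhelming probability. \qed

\subsection{Few generators}\label{subsection:tubes}

In this model we use the following estimate. Expose $j$ relators letter by letter, and suppose that some conditions determine $\kappa$ of the letters from letters exposed earlier. Then
\begin{equation}\label{eq:letters}
\Pr(\text{the conditions hold})\le 2^jq^{-\kappa}.
\end{equation}
The factor $2^j$ allows for conditioning reduced words to be cyclically reduced. An {\em arc} of a spine is a maximal path of glued edges whose inner vertices have degree $2$.

We prove part (1) of the Window Theorem. We may assume $N=\lceil Cq^{n/2}n^{-3}\rceil$. It is enough to show that any two distinct letters $y,z$ are equal in $G$ with overwhelming probability. Let $s$ be an even integer within $2$ of $\log n$. Below, $c$ denotes positive constants depending only on $k$.

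We build a family of spines with long arcs, called {\em tubes}. Start with two faces glued along $\lfloor n/2\rfloor$ consecutive sides. Suppose $j$ faces have been assembled into an oriented disc, and let $\alpha_j$ be the part of its boundary on the $j$th face. Glue the next face along a boundary path chosen as follows:
\begin{itemize}
\item the path starts at a point of $\alpha_j$ whose distance from the beginning of $\alpha_j$ lies in $[n/3,\,0.34n]$, and runs forward; and
\item its length is such that the new boundary length lies in $[n,\,1.01n]$.
\end{itemize}
For face $s-1$ we make the new boundary length exactly $n$, which parity allows. Glue face $s$ along the whole boundary. Finally, unglue the middle edge of the longest arc of face $s$.

Measure the boundary in units of $n/6$, up to small errors which do not accumulate. At a typical stage $\alpha_j=[0,3]$, the boundary passes from one face to another at $0$, $3$ and $4$, and the next face is glued along $[2,5]$. So a tube is a disc with two free sides and $O(s)$ vertices of degree $3$, all other vertices have degree $2$, and every arc has length at least $n/7$. There are at least $(cn^2)^{s-4}$ tubes, all with the same arrangement of arcs.

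Fix a set of $s$ relators. A {\em pattern} is the pairing of their slots obtained by choosing a tube, assigning the relators to its faces, and choosing a starting corner in each face. The pattern {\em holds} if this labels the tube, and the two free sides, read from a specified boundary vertex, carry $y$ and $z$. In that case $y=z$ in $G$. The arrangement of arcs has at most $4$ symmetries, so the number of patterns lies between $s!\,(cn^3)^sn^{-O(1)}$ and $n^{O(s)}$.

Each pattern holds with probability at least $c^sq^{-ns/2}$. To see this, choose distinct outgoing letters at each vertex of degree $3$, and then fill in the arcs with reduced words.

Suppose that two different patterns hold. An arc is a maximal common subword of the two faces along it, since it ends at vertices with three distinct outgoing letters. So two arcs that have a pair of slots in common are equal. Hence the second pattern has an arc none of whose pairs belongs to the first. In the union of the first pairing with this arc, every cycle contains at least two new pairs. By \eqref{eq:letters}, both patterns hold with probability at most $2^sq^{-ns/2+1-n/14}$.

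This is negligible even after summing over all pairs of patterns. So the number $Y$ of $s$-element sets of relators on which some pattern holds satisfies
$$\E Y\ge\binom Ns s!\,(cn^3)^sn^{-O(1)}q^{-ns/2}\ge (cC)^sn^{-O(1)},$$
which tends to infinity if $C$ is large.

Finally, condition on the relators in one set, and consider a second set sharing $h$ of them, where $0<h<s$. In any pattern on the second set, some arc joins a shared relator to a new one. So at least $n(s-h)/2+n/14-1$ new letters are determined. There are at most $2^sN^{s-h}$ such sets, and $N\le q^{n/2}$. The conditional expected number on which some pattern holds is therefore at most $n^{O(s)}q^{-n/14}=o(1)$. Disjoint sets are independent, so $Y>0$ with overwhelming probability by Chebyshev's inequality. \qed

\section{Taking spines apart}\label{section:apart}

Until \S~\ref{subsection:few} we are in the setting of the Collapse Theorem, with $x\mu<1$. Fix $\eta>0$ with $x\mu e^{\eta}<1$, and put
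$$\lambda=\log\log k,\qquad J=\lfloor\log^5k\rfloor.$$
Implied constants depend only on $n$, $x$ and $\eta$.

\subsection{Spines without repetition}

Let $S$ be a set of cyclically reduced words of length $n$. Let $e(S)$ be the number of generators that occur in $S$, with either sign, and define
$$\delta(S)=e(S)-n|S|/2.$$
Let $\Sigma(S)$ be the labeled spine with one face for each word of $S$, in which two sides are glued when they carry a generator that occurs exactly twice in $S$.

The {\em remainder} $E$ is the union of all $S\subset R$ with $|S|\le 2J$ for which $\Sigma(S)$ is a closed connected surface with $\chi\ge 0$.

\begin{lemma}\label{lemma:typical}
The following hold with overwhelming probability.
\begin{enumerate}
\item Every $S\subset R$ with $|S|\le 2J$ has $\delta(S)\ge-\lambda^2|S|/\log k$.
\item No nonempty $S\subset R$ with $|S|\le 2J$ satisfies both
$$\omega(\Sigma(S))\le\lambda^{-10}|S|\quad\text{and}\quad\delta(S)\log 2k\le\eta|S|.$$
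\item $|E|\le\lambda$.
\end{enumerate}
Moreover, the probability that $E$ is empty is bounded away from zero.
\end{lemma}

\begin{proof}
Write $s=|S|$, so that $\log 2s=O(\lambda)$.

(1) There are at most $(2ns)^{ns}$ ways to decide which slots carry equal or inverse letters. For each, the expected number of sets $S\subset R$ is at most $(2k)^ep^s\le x^s(2k)^\delta$. If the inequality fails, then also $\delta\le-1/2$, and so $(2k)^\delta\le k^{-1/4}e^{-\lambda^2s/2}$. Since $(2ns)^{ns}x^s=e^{O(\lambda s)}$, the sum over all cases tends to zero.

(2) Here $s\ge\lambda^{10}$, since $\omega\ge 1$. By Lemma~\ref{lemma:count}(2) there are $\mu^se^{O(s/\lambda^3)}$ possibilities for $\Sigma(S)$. There are at most $(2b)^b=e^{O(s/\lambda^9)}$ ways to decide which free sides carry equal or inverse letters. Given these data, we choose the letters, and a starting corner and direction in each face. So the expected number of sets $S\subset R$ is at most
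$$(2k)^e(2n)^sp^s=x^s(2k)^\delta\le(xe^\eta)^s.$$
The sum of $(x\mu e^\eta)^se^{O(s/\lambda^3)}$ over $s\ge\lambda^{10}$ tends to zero.

(3) A set in the definition of $E$ has $\delta=0$ and $\omega\le 3$. By the same count, $\sum_S|S|\,p^{|S|}$, taken over all possible such sets, is at most $\sum_s s(x\mu)^se^{O(\sqrt s\log^2 2s)}=O(1)$. Markov's inequality gives (3).

The events $S\not\subset R$ are decreasing. So Harris's inequality gives $\Pr(E=\emptyset)\ge\prod_S(1-p^{|S|})$, which is bounded away from zero.
\end{proof}

From now on we assume (1)--(3), and that $k$ is large.

\subsection{Setting aside the remainder}

Call a generator {\em special} if it occurs in $E$, and {\em ordinary} otherwise. We use the same words for slots and sides.

Every special generator occurs at least twice in $E$, so $\delta(E)\le 0$. On the other hand $2\delta$ is an integer, so Lemma~\ref{lemma:typical}(1) gives $\delta(S)\ge 0$ whenever $|S|\le\lambda+1$. It follows that
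\begin{itemize}
\item every special generator occurs exactly twice in $E$; and
\item every relator outside $E$ has an ordinary slot.
\end{itemize}

For $S\subset R\setminus E$, let $\delta'(S)$ be the number of ordinary generators occurring in $S$, minus $n|S|/2$. Then $\delta'(S)=\delta(S\cup E)$. So if $|S|\le J$, then
\begin{equation}\label{eq:crude}
\delta'(S)\ge-\epsilon|S|,\qquad\text{where }\epsilon=2\lambda^3/\log k.
\end{equation}

\begin{proposition}\label{prop:isoperimetric}
Let $\Delta$ be a reduced planar spine with $F$ faces, labeled by relators in $R\setminus E$, in which every special side is free. Let $L$ be the number of ordinary free sides. Then $L\ge F/(2\log^2k)$.
\end{proposition}

By Lemma~\ref{lemma:cut}(1), we can cut $\Delta$ into pieces with at most $J$ faces while increasing $L$ by only $O(F/\log^{5/2}k)$. So it is enough to derive a contradiction from the assumptions
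$$F\le J,\qquad L<F/\log^2k.$$
This occupies the next three subsections.

\subsection{The layering move}

The {\em multiplicity} of a relator, or of any of its slots, is the number of faces of $\Delta$ labeled by that relator. For $t\ge 1$ let $S_t$ be the set of relators of multiplicity at least $t$. Thus $\sum_t|S_t|=F$.

Unglue every edge of $\Delta$, and sort the faces into piles, so that the $t$th pile contains one copy of each relator in $S_t$. Within the $t$th pile, glue two sides when they carry an ordinary generator that occurs exactly twice in $S_t$. The resulting spine is the {\em layer} $\Sigma_t$. If $\Delta$ were a cover of a closed spine $\Sigma(S)$, the layers would all be copies of $\Sigma(S)$. We show that the general case is not far from this.

For an ordinary generator $y$, list the slots of $S_1$ that carry it in order of decreasing multiplicity $m_1\ge m_2\ge\cdots$, with $m_j=0$ once the list ends. Put
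$$M_y=\sum_{j\ge 2}m_j,\qquad X_y=\sum_{j\ge 3}m_j,\qquad X=\sum_yX_y.$$
Let $L_y$ be the number of free sides of $\Delta$ that carry $y$, and let $\sigma$ be the number of special sides of $\Delta$.

Since $\Delta$ is reduced, each copy of the first slot is free or is glued to a copy of another slot. So
\begin{equation}\label{eq:balance}
m_1\le M_y+L_y.
\end{equation}
The generator $y$ occurs in exactly $m_1$ of the sets $S_t$. Therefore
\begin{equation}\label{eq:linear}
2\sum_t\delta'(S_t)=\sum_y(m_1-M_y)-\sigma\le L-\sigma.
\end{equation}
Together with \eqref{eq:crude}, this gives $\sigma\le L+2\epsilon F$.

To bound $X$ we repeat this sum with decreasing weights. Let $\phi(m)=m\log(enF/m)$ and $\phi(0)=0$. This function is increasing and concave on $[0,nF]$, so the weights $w_t=\phi(t)-\phi(t-1)$ lie between $0$ and $W=\phi(1)=O(\lambda)$. By \eqref{eq:balance} we have $\phi(m_1)\le\phi(M_y)+WL_y$. Also $m_j\le M_y/2$ for $j\ge 3$, and so
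$$\sum_{j\ge 2}\phi(m_j)=\phi(M_y)+\sum_{j\ge 2}m_j\log(M_y/m_j)\ge\phi(M_y)+X_y\log 2.$$
Using \eqref{eq:crude} again, we obtain
$$-2\epsilon WF\le 2\sum_tw_t\,\delta'(S_t)\le\sum_y\Bigl(\phi(m_1)-\sum_{j\ge 2}\phi(m_j)\Bigr)\le WL-X\log 2.$$
Hence
\begin{equation}\label{eq:small}
L+\sigma+X=O(Z),\qquad\text{where }Z=\lambda^4F/\log k.
\end{equation}

\subsection{The topology of the layers}

\begin{lemma}\label{lemma:layers}
We have $\sum_tb(\Sigma_t)=O(Z)$ and $\sum_t\chi(\Sigma_t)\ge-O(Z)$.
\end{lemma}

\begin{proof}
An ordinary generator $y$ occurs exactly once in $m_1-m_2\le X_y+L_y$ layers. If it occurs $d\ge 3$ times in a layer, it gives $d\le 3(d-2)$ free sides there, and these add up to at most $3X_y$. So $\sum_tb(\Sigma_t)\le\sigma+L+4X$, which proves the first claim.

The layers have $F$ faces and $nF/2+O(Z)$ edges in total, as does $\Delta$. Since $\Delta$ is planar, $\chi(\Delta)\ge-L-\sigma$. It remains to show that the layers have at least as many vertices as $\Delta$, up to an error $O(Z)$.

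Let $\Sigma^*$ be the spine with one face for each relator in $S_1$, in which the first two slots of each ordinary generator are glued. Call a side of $\Delta$ {\em regular} if it lies in an edge that joins copies of these two slots. At most $L+\sigma+2X$ sides are irregular. So all but $O(Z)$ vertices of $\Delta$ meet only regular sides.

The link of such a vertex covers the link of an interior vertex $v$ of $\Sigma^*$, and therefore contains a copy of every corner at $v$. Let $m(v)$ be the least multiplicity of a relator with a corner at $v$. Then at most $m(v)$ vertices of $\Delta$ lie over $v$.

On the other hand, for $t\le m(v)$ the vertex $v$ is also a vertex of $\Sigma_t$, unless the generator on some edge at $v$ has a third slot in $S_t$. A generator $y$ spoils at most $2m_3\le 2X_y$ pairs $(v,t)$ in this way. So the layers have at least $\sum_vm(v)-2X$ vertices, as required.
\end{proof}

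\subsection{Choosing a layer}

Put $D_t=2b(\Sigma_t)-\chi(\Sigma_t)$. We claim that
\begin{equation}\label{eq:omega}
\omega(\Sigma_t)\le 5D_t.
\end{equation}
Both sides are sums over components. A component with boundary has $2b-\chi\ge b+g\ge 1$. A closed component has $\chi<0$, since otherwise its relators would belong to $E$; so $g\ge 3$ and $g+1\le 5(g-2)$. This proves \eqref{eq:omega}.

By \eqref{eq:linear} and Lemma~\ref{lemma:layers},
$$\sum_t\bigl(\delta'(S_t)\log 2k+\lambda^{15}D_t\bigr)\le L\log 2k+O(\lambda^{15}Z)<\eta F=\eta\sum_t|S_t|.$$
So there is a $t$ with $S_t$ nonempty and
$$\delta'(S_t)\log 2k+\lambda^{15}D_t<\eta|S_t|.$$
By \eqref{eq:crude} and \eqref{eq:omega}, it follows that $1\le\omega(\Sigma_t)=O(\lambda^{-12}|S_t|)$. In particular $\lambda=O(\lambda^{-11}|S_t|)$.

Let $S=S_t\cup E$. The spine $\Sigma(S)$ is the disjoint union of $\Sigma_t$ and a spine with at most $\lambda$ faces. Hence
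$$\omega(\Sigma(S))\le\omega(\Sigma_t)+O(\lambda)\le\lambda^{-10}|S|.$$
Also $\delta(S)\log 2k=\delta'(S_t)\log 2k<\eta|S|$. This contradicts Lemma~\ref{lemma:typical}(2), and proves Proposition~\ref{prop:isoperimetric}. \qed

\subsection{Conclusion of the Collapse Theorem}

Let $\overline G$ be the quotient of $G$ obtained by killing the special generators. It is presented by the ordinary generators and the relators of $R\setminus E$ with their special letters erased.

Given a reduced diagram over this presentation, restore the erased letters as free sides. The result is a spine to which Proposition~\ref{prop:isoperimetric} applies. So $\overline G$ satisfies a linear isoperimetric inequality, and is hyperbolic. Likewise there are no reduced spherical diagrams, so the presentation complex is aspherical and $\overline G$ is torsion-free.

With overwhelming probability $|R|$ is of order $k^{n/2}$, so this complex has Euler characteristic greater than $1$. Hence $\overline G$ is neither trivial nor infinite cyclic. This proves part (2). When $E$ is empty we have $G=\overline G$, which proves the first half of part (3).

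Next we show that the group $G_E$, with the special generators and the relators $E$, embeds in $G$. Take a diagram of least area for a word in the special generators that is trivial in $G$. Its faces labeled by $R\setminus E$, glued along ordinary edges only, form a spine as in Proposition~\ref{prop:isoperimetric} with $L=0$. So there are no such faces, and the word is trivial in $G_E$.

Finally, consider the pairs of words $\{abu,\,bau\}$, where $u=c_1\cdots c_{n-2}$ and $a,b,c_1,\ldots,c_{n-2}$ are distinct generators. There are $(1/2-o(1))k^n$ such pairs, they are disjoint, and $p^2$ is of order $k^{-n}$. So $R$ contains one with probability bounded away from zero.

The spine of such a pair is a torus, so the pair lies in $E$, and its generators occur nowhere else in $E$. Thus $G_E$ has the free factor
$$\langle a,b,c_1,\ldots,c_{n-2}\mid abu,\ bau\rangle,$$
which is the free product of $\Z^2$ and a free group. This completes the proof of the Collapse Theorem. \qed

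\subsection{Few generators}\label{subsection:few}

It remains to prove part (2) of the Window Theorem. Let $J=C_1n^2$, where $C_1$ is a large absolute constant. We show that, with overwhelming probability, every connected reduced planar spine with $F\le J$ faces has at least $F/100$ free sides.

This is enough. By Lemma~\ref{lemma:cut}(1), every reduced planar spine with $F$ faces then has at least $F/200$ free sides. So $G$ is hyperbolic, and its presentation complex is aspherical. Since $N>k$, this complex has Euler characteristic greater than $1$, so $G$ is infinite and torsion-free.

Suppose that $\Delta$ is a counterexample, with $L<F/100$ free sides. Capping off its boundary circles and applying Euler's formula shows that it has at most $3(F+L)\le 3.03F$ arcs. List its distinct relators $r_1,r_2,\ldots$ in order of decreasing multiplicity $m_1\ge m_2\ge\cdots$, and order the slots lexicographically. The idea is to keep a single, well chosen copy of each relator.

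Let $f$ be a face labeled $r_i$. The {\em record} of $f$ lists each passage of its boundary along an arc whose other side is labeled $r_j$ with $j\le i$. An entry gives $j$, the length of the arc, its starting positions in $r_i$ and $r_j$, and the relative direction.

Give an entry weight $n^{-6.2}$ if $j<i$, and weight $n^{-3.1}$ if $j=i$. Let $w(f)$ be the product of the weights of the entries in the record. There are $O(n^5)$ possible entries of the first kind and $O(n^3)$ of the second. So for large $n$ the weights of all possible records for $r_i$ add up to at most $2$. Each arc gives one entry of the first kind or two of the second, and therefore $\prod_fw(f)\ge n^{-19F}$.

Let $\kappa(f)$ be the number of sides of $f$ that are glued to a copy of an earlier slot. This number is determined by the record. Since $\Delta$ is reduced, $\sum_f\kappa(f)=(nF-L)/2$. Define
$$\beta(f)=\kappa(f)\log q+\log w(f)-\theta,\qquad\theta=\tfrac n2\log q-19.5\log n.$$
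Then $\sum_f\beta(f)\ge 0$ for large $n$.

Among the faces labeled $r_i$, choose $f_i$ to maximize $\beta$. Then $\sum_im_i\beta(f_i)\ge 0$. Since the $m_i$ decrease, summation by parts gives a $j\ge 1$ with $\sum_{i\le j}\beta(f_i)\ge 0$.

The records of $f_1,\ldots,f_j$ involve only $r_1,\ldots,r_j$. By \eqref{eq:letters}, a given $j$-tuple of relators obeys these records with probability at most
$$2^jq^{-\sum_i\kappa(f_i)}\le 2^je^{-j\theta}\prod_{i\le j}w(f_i).$$
Now sum over the records, over the at most $N^j$ tuples, and over $j$. The probability that a counterexample exists is at most
$$\sum_{j\ge 1}(4Ne^{-\theta})^j\le\sum_{j\ge 1}(4n^{-1/2})^j,$$
which tends to zero. This completes the proof of the Window Theorem. \qed

\end{document}
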